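\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Bulk Universality for Sums of Randomly Relabeled Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $A + PBP^T$, where $A$ and $B$ are deterministic real symmetric matrices and $P$ is a uniformly random permutation matrix. We assume that, for each of $A$ and $B$, most diagonal entries of the resolvent are close to a common value. The matrices may be sparse or dense; $B$ is subject to a second moment condition, and $A$ to no moment condition. Unless one of them is asymptotically scalar or both are asymptotically matchings, we show that the local eigenvalue statistics converge to those of the Gaussian Orthogonal Ensemble (GOE), outside a set of bulk energies of vanishing measure. We also show that the empirical spacing distribution converges to the Gaudin-Mehta law and that almost all bulk eigenvectors are asymptotically Gaussian. The proof passes through a local law on the optimal scale, which we deduce from the macroscopic law by an entropy argument.
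\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wigner proposed that the fine structure of the spectrum of a large and complicated symmetric operator should not depend on the operator. For matrices with independent entries this became the \emph{Wigner-Dyson-Mehta conjecture} \cite{Meh}, which is now a theorem in considerable generality \cite{EY}. Aggarwal \cite{Agg} showed that it asks very little of the laws of the entries: $2+\varepsilon$ moments are enough. A feature of that work is that the resolvent does not behave well at every index. Only most of its diagonal entries are close to a common value.

Wigner's proposal makes no mention of independent entries, so one would like to know how little randomness is really needed. In this paper we show that the entries need not be random at all. Take two deterministic matrices, each having the property just described on the macroscopic scale. Relabel the rows and columns of one of them by a uniformly random permutation, and add them. Apart from degenerate cases, the sum has GOE local statistics. The same theorem covers a lattice with a random matching added, two copies of a Paley matrix, and two copies of one fixed heavy-tailed Wigner matrix.

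We state the results in Section \ref{Model} and compare them with earlier work in Section \ref{Context}. Section \ref{LocalLaw} contains the two statements on which their proofs rest.

\subsection{The Model and Results}
\label{Model}

Let $[N] = \{1, \ldots, N\}$, let $\HH$ be the upper half plane, and let $m_\mu(z) = \int (x-z)^{-1} \mu(dx)$. All matrices depend on $N$, which tends to $\infty$ along any infinite set of integers.

\begin{definition}
\label{homogeneous}
A sequence of $N \times N$ real symmetric matrices $A$ is \emph{homogeneous with law $\mu$}, where $\mu$ is a probability measure on $\R$, if
\[
\lim_{N \to \infty} \frac1N \sum_{a=1}^N \big| (A-z)^{-1}_{aa} - m_\mu(z) \big| = 0 \qquad \text{for each fixed } z \in \HH .
\]
It is \emph{asymptotically a matching} if $[N]$ can be partitioned into sets of size at most two in such a way that the sum of $|(A-\ii)^{-1}_{ac}|^2$, over $a$ and $c$ in different sets, is $o(N)$.
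\end{definition}

\begin{definition}
\label{model}
Let $A$ and $B$ be deterministic and real symmetric, let $\sigma$ be a uniformly random permutation of $[N]$, and set $B_\sigma = \{ B_{\sigma(a) \sigma(c)} \}$. We call $H = A + B_\sigma$ a \emph{relabeled sum} if the following hold.
\begin{enumerate}
\item[\textbf{A1.}] $A$ and $B$ are homogeneous with laws $\mu_A$ and $\mu_B$, neither of which is a point mass.
\item[\textbf{A2.}] $N^{-1} \Tr B^2$ converges to $\int x^2 \mu_B(dx)$, which is finite.
\item[\textbf{A3.}] There is no subsequence along which $A$ and $B$ are both asymptotically matchings.
\end{enumerate}
\end{definition}

\begin{rem}
Assumption \textbf{A3} holds automatically if $\mu_A$ or $\mu_B$ has at least three points in its support. Indeed, if $A$ is asymptotically a matching, then $f(A)$ is nearly block diagonal for every $f \in C_0(\R)$. Three orthonormal functions $f$ in $L^2(\mu_A)$ would then give, for most $a$, three nearly orthonormal vectors $f(A) e_a$ close to a plane. Observe also that if $\|A\|$ is bounded, then $(A - \ii)^{-1}$ may be replaced by $A$ in the definition of an asymptotic matching.
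\end{rem}

Let $\lambda_1 \le \cdots \le \lambda_N$ be the eigenvalues of $H$, and let $\psi_1, \ldots, \psi_N$ be any corresponding real orthonormal eigenvectors. The empirical spectral distribution of $H$ converges to the free convolution $\mu_A \boxplus \mu_B$ (see Lemma \ref{macro}). We call a compact interval $I$ of positive length a \emph{bulk interval} if this measure has a continuous positive density $\rho$ on a neighborhood of $I$. By a theorem of Belinschi \cite{Bel}, bulk intervals exhaust the mass of $\mu_A \boxplus \mu_B$, apart from finitely many atoms. For $E$ near $I$, define the point process
\[
\mathcal{X}_{N,E} = \sum_{\ell=1}^N \delta_{N \rho(E) (\lambda_\ell - E)} .
\]
Let $\Sine$ denote the bulk limit of the GOE, normalized to have intensity one. The law $\mathfrak{p}$ of its typical gap is the \emph{Gaudin-Mehta law}. In the three theorems below, $H$ is a relabeled sum and $I$ is a bulk interval.

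\begin{thm}
\label{sine}
For every bounded function $F$ on locally finite point configurations that is continuous in the vague topology,
\[
\lim_{N \to \infty} \int_I \big| \E F(\mathcal{X}_{N,E}) - \E F(\Sine) \big| \, dE = 0 .
\]
\end{thm}

Equivalently, there are deterministic sets $I_N \subseteq I$ with $|I \setminus I_N| \to 0$ such that $\mathcal{X}_{N,E_N}$ converges in law to $\Sine$ for every choice of $E_N \in I_N$. The next two theorems concern a single sample of $H$.

\begin{thm}
\label{gaps}
The empirical distribution of the gaps $N \rho(\lambda_\ell) (\lambda_{\ell+1} - \lambda_\ell)$, over those $\ell$ with $\lambda_\ell \in I$, converges weakly in probability to $\mathfrak{p}$.
\end{thm}

\begin{thm}
\label{vectors}
Let $d_\ell$ be the quadratic Wasserstein distance between $N^{-1} \sum_a \delta_{\sqrt{N} \psi_\ell(a)}$ and the standard Gaussian law. Then $N^{-1} \E \sum_{\lambda_\ell \in I} d_\ell$ tends to $0$.
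\end{thm}

\begin{rem}
\label{sharp}
The exceptional energies in Theorem \ref{sine} cannot be removed. Fix $E \in I$, and replace each of $A$ and $B$ by its direct sum with $E/2$ times an identity matrix of size $\lfloor N^{2/3} \rfloor$. This changes neither the assumptions nor $\rho$, but it makes $E$ an eigenvalue of multiplicity at least of order $N^{1/3}$, with high probability.

Assumption \textbf{A3} cannot be removed either. If $A$ and $B$ are adjacency matrices of perfect matchings, then $H$ is that of a union of cycles, and each of its eigenvalues in $(-2,2)$ has even multiplicity. Diagonal matrices show that homogeneity cannot be replaced by convergence of the empirical spectral distributions.
\end{rem}

By conditioning and passing to subsequences, the theorems extend to random $A$ and $B$ that are independent of $\sigma$ and satisfy the assumptions in probability.

\begin{exa}
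\label{examples}
The theorems apply in the following cases.
\begin{enumerate}
\item $A$ and $B$ are adjacency matrices of vertex-transitive graphs, of fixed degrees $d \ge 2$ and $d' \ge 1$, whose spectral distributions converge. This includes the small-world graph obtained by adding a random perfect matching to a discrete torus of any dimension.
\item $A = B = \{ N^{-1/2} \chi(a-c) \}$, where $N \equiv 1 \pmod 4$ is prime and $\chi$ is the Legendre symbol.
\item $B$ is a generalized Wigner matrix with $2+\varepsilon$ moments, which is homogeneous by \cite[Theorem 1.11]{Agg}, and $A$ is any homogeneous matrix whose law is not a point mass. One may freeze a typical sample of $B$ and take $A = B$.
\item $A$ and $B$ are diagonal matrices conjugated by independent Haar orthogonal matrices. Their spectral distributions must converge to laws other than point masses, and \textbf{A2} must hold.
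\item $H$ is a sum of $d \ge 3$ independent uniform perfect matchings. Here $A$ is the sum of $d-1$ of them, which is homogeneous by Lemma \ref{macro}. By contiguity \cite{Wor}, Theorem \ref{gaps} then also holds for the uniform $d$-regular graph on an even number of vertices.
\end{enumerate}
\end{exa}

\subsection{Context}
\label{Context}

Most proofs of bulk universality, including that of \cite{Agg}, follow the three-step strategy \cite{EY}. One proves a local law, runs Dyson Brownian motion for a short time, and compares the result with the original matrix. Bourgade-Huang \cite{BH} recently showed that the last two steps can be replaced by a verification of the microscopic loop equations. Recent universality results for models built from independent entries include \cite{HK, ER, Poly}.

For the sum of two matrices conjugated by a Haar matrix, Bao-Erd\H{o}s-Schnelli \cite{BES} proved the local law on the optimal scale, and Che-Landon \cite{CL} proved bulk universality. Both works use the continuous symmetry of the Haar measure. For conjugation by a permutation, the macroscopic behavior was determined by Au-C\'ebron-Dahlqvist-Gabriel-Male \cite{ACDGM}, and a rate of convergence was studied by Imbert \cite{Imb}. We know of no earlier result on local statistics for general $A$ and $B$ in this setting.

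The closest results concern random $d$-regular graphs. Bulk universality was proved for growing $d$ in \cite{BHKY, BH}. For fixed $d \ge 3$, it was proved in 2026 by He-Huang-Wang \cite{HHW} and in a preprint of OpenAI \cite{OAI}. These two works start from the local law of Huang-Yau \cite{HY}, whose proof uses the tree structure of the graph; a local law for random lifts was obtained by Huang-Xu \cite{HX}. For their own models, \cite{CL, HHW, OAI} prove more than we do, since they allow no exceptional energies. Thus the last two cases of Example \ref{examples} are mainly new proofs. Nor do our theorems contain that of \cite{Agg}, since a Wigner matrix need not be a relabeled sum. What is new here is the class of models. The matrices $A$ and $B$ need have no local geometry, no independence, and no bound on their norms, and nothing is assumed about their spectra below the macroscopic scale.

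Several of our tools come from earlier work. Backhausz-Szegedy \cite{BS} introduced the use of entropy and heat flow to show that approximate eigenvectors of random regular graphs are Gaussian. Dembo-McKenzie \cite{DM} extended this to graphs of finite cone type, by decomposing the Gaussian wave through the Green's function. Both \cite{HHW} and \cite{OAI} smooth an eigenvector by a Gaussian field with covariance $\Im (H-z)^{-1}$, whose entropy is a logarithmic determinant. Both also obtain a continuous symmetry of the microscopic limit by combining a switching with the rotation invariance of Gaussian eigenvectors. We further use the random ordering from Radhakrishnan's proof of Br\'egman's theorem \cite{Rad}, averages of Herglotz functions over the energy in the spirit of Aizenman-Warzel \cite{AW}, and the recovery of a point process from large corners of an invariant matrix as in Borodin-Olshanski \cite{BO}.

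Our main departure is in the order of the argument. We first prove Gaussianity, for general $A$ and $B$, from macroscopic information alone. We then \emph{deduce} the local law from it. Finally we identify the limit through the Circular Orthogonal Ensemble (COE), using neither Dyson Brownian motion nor loop equations.

\subsection{Approximate Eigenvectors and the Local Law}
\label{LocalLaw}

Write $m_A$, $m_B$, and $m$ for the Stieltjes transforms of $\mu_A$, $\mu_B$, and $\mu_A \boxplus \mu_B$. By \cite{Bia, BB}, there are analytic \emph{subordination functions} $w_A, w_B : \HH \to \HH$ such that
\begin{equation}
\label{subordination}
m(z) = m_A \big( w_A(z) \big) = m_B \big( w_B(z) \big), \qquad w_A(z) + w_B(z) - z = - \frac{1}{m(z)} .
\end{equation}
Each of them satisfies $\Im w(z) \ge \Im z$ and $w(\ii y) / \ii y \to 1$ as $y \to \infty$.

We call $E_0 \in I$ \emph{regular} if $w_A(E_0 + \ii \eta)$ and $w_B(E_0 + \ii \eta)$ converge to points of $\HH$ as $\eta \to 0$, and if the limits satisfy
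\begin{equation}
\label{regular}
\big( m_A'(w_A) - m^2 \big) \big( m_B'(w_B) - m^2 \big) \ne m^4 .
\end{equation}
Almost every point of $I$ is regular (Lemma \ref{aeregular}). From now on we fix a regular $E_0$. The symbols $w_A$, $w_B$, and $m$ without an argument denote the limits at $E_0$, so that $\Im m = \pi \rho(E_0)$.

Let $G = G(z) = (H-z)^{-1}$, and define
\[
K(z) = \begin{bmatrix} G & G B_\sigma - \frac12 \\ B_\sigma G - \frac12 & B_\sigma G B_\sigma - B_\sigma \end{bmatrix}, \qquad
K_* = \begin{bmatrix} m & \frac12 + w_B m \\ \frac12 + w_B m & w_B (1 + w_B m) \end{bmatrix}, \qquad \Sigma = \Im K_* .
\]
For $a, c \in [N]$, let $K_{ac}$ be the $2 \times 2$ matrix formed by the $(a,c)$ entries of the four blocks of $K$.

For $x \in \R^{N \times k}$, let $x_a$ be its $a$-th row and $\|x\|$ its Euclidean norm. Let $\widehat{\mu}_x$ be the empirical law, over $a \in [N]$, of the $2 \times k$ matrices with rows $x_a$ and $(B_\sigma x)_a$. Let $\mathcal{G}_k$ be the set of Gaussian laws on $\R^{2 \times k}$ under which the covariance between any two columns, equal or not, is a scalar multiple of $\Sigma$. Their means are arbitrary, and they may be degenerate. The set $\mathcal{G}_k$ is closed in the bounded Lipschitz distance, which we use below.

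\begin{thm}
\label{gaussian}
Fix $k \ge 1$, $C > 0$, and a sequence $\delta_N \to 0$. Call $x \in \R^{N \times k}$ admissible if
\[
\|x\|^2 + \|B_\sigma x\|^2 \le CN, \qquad \| (H - E_0) x \|^2 \le \delta_N N .
\]
Then the supremum, over all admissible $x$, of the distance from $\widehat{\mu}_x$ to $\mathcal{G}_k$ tends to $0$ in probability.
\end{thm}

\begin{thm}
\label{local}
Let $\eta_N \to 0$ be slow, in the sense of Definition \ref{slow} below. Let $E$ have the Cauchy law with center $E_0$ and scale $\eta_N$, and let $a$ and $c$ be uniform in $[N]$, with $E, a, c, \sigma$ independent. For any sequence $L_N \to \infty$ with $L_N \le N \eta_N / 2$, we have in probability that
\[
K_{aa} (E + \ii L_N / N) \to K_*, \qquad K_{ac} (E + \ii L_N / N) \to 0 .
\]
\end{thm}

The sequence $L_N$ may diverge arbitrarily slowly. Hence the same limits hold at $E + \ii L/N$ if first $N$ and then $L$ tends to $\infty$.

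\section{Preliminaries and Outline of the Proof}

\subsection{Matrix Identities}

The matrix $K(z)$ is symmetric and analytic on $\HH$, and $\Im K \ge 0$. Indeed, up to a real matrix independent of $z$, it equals
\begin{equation}
\label{spectral}
\sum_{\ell=1}^N \frac{1}{\lambda_\ell - z} \begin{bmatrix} \psi_\ell \\ B_\sigma \psi_\ell \end{bmatrix} \begin{bmatrix} \psi_\ell \\ B_\sigma \psi_\ell \end{bmatrix}^T .
\end{equation}
Define two vectors in $\C^2$ by
\[
p_A = (\Im w_A)^{1/2} \, m \begin{bmatrix} 1 \\ w_B \end{bmatrix}, \qquad p_B = (\Im w_B)^{1/2} \, m \begin{bmatrix} 1 \\ E_0 - w_A \end{bmatrix} .
\]
By \eqref{subordination}, $1/m = E_0 - w_A - w_B$, so $\Im m = |m|^2 (\Im w_A + \Im w_B)$. Direct computation gives
\begin{equation}
\label{sigma}
\det K_* = - \tfrac14, \qquad \Sigma = p_A p_A^* + p_B p_B^*, \qquad \det \Sigma = |m|^2 \, \Im w_A \, \Im w_B > 0 .
\end{equation}

For $J \subseteq [N]$, let $K_J = \{ K_{ac} \}_{a, c \in J}$, which acts on $\C^2 \otimes \C^J$. A $2 \times 2$ matrix acts on this space through the first factor. We set
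\begin{equation}
\label{mj}
M_J = \Sigma^{-1/2} (K_J - \Re K_*) \Sigma^{-1/2}, \qquad \Omega = \begin{bmatrix} 0 & 1 \\ -1 & 0 \end{bmatrix} .
\end{equation}

Fix distinct $a, c \in J$, and mark with a tilde the objects obtained when $\sigma$ is replaced by $\sigma \circ (a \, c)$. For $F \in \C^2 \otimes \C^J$, let $F_- \in \C^2$ be its component along $e_- = (e_a - e_c)/\sqrt2$. Let $\mathcal{T}$ be the linear map on pairs $(F, Y)$ of such vectors that acts by
\[
(F_-, Y_-) \longmapsto \big( 2 \Omega^{-1} Y_-, \tfrac12 \Omega F_- \big)
\]
and fixes the components orthogonal to $e_-$. It is real, and it preserves the symplectic form $F \cdot Y' - Y \cdot F'$.

\begin{lem}
\label{switching}
If $z$ is an eigenvalue of neither $H$ nor $\widetilde{H}$, then $\mathcal{T}$ maps the graph $\{ (F, K_J F) \}$ onto the graph of $\widetilde{K}_J$.
\end{lem}

\begin{proof}
Let $X = (x, (z-A)x)$ and $X' = (x', B_\sigma x')$ with $x, x' \in \C^N$, and let $F = (f,g) \in \C^{2N}$. The equation $X - X' = \Omega F$ is equivalent to $x = G(f + B_\sigma g)$ and $x' = x - g$, and these give $(X + X')/2 = KF$. So the graph of $K$ is the set of all pairs $\big( \Omega^{-1}(X - X'), (X + X')/2 \big)$. The transposition acts on $X'$ by changing the sign of $X'_-$, which is the map $\mathcal{T}$ on these pairs. To finish, take $F$ supported in $J$ and restrict $KF$ to $J$.
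\end{proof}

Let us write a symmetric matrix in blocks, the first of which corresponds to $e_-$. If that block $\alpha$ is invertible, then $\Omega \alpha^{-1} \Omega = -\alpha / \det \alpha$, and the action of $\mathcal{T}$ on graphs reads
\begin{equation}
\label{blocks}
\begin{bmatrix} \alpha & \beta \\ \beta^T & \gamma \end{bmatrix} \longmapsto \begin{bmatrix} - \alpha / (4 \det \alpha) & - \frac12 \Omega \alpha^{-1} \beta \\ \frac12 \beta^T \alpha^{-1} \Omega & \gamma - \beta^T \alpha^{-1} \beta \end{bmatrix} .
\end{equation}
By \eqref{sigma}, this map fixes $K_* \otimes \Id$.

\subsection{The Macroscopic Estimates}

The following lemma is the only spectral input to the proof. We derive it from \cite{ACDGM} in Appendix \ref{Appendix}. Here $K_*(z)$ is $K_*$ with $m(z)$ and $w_B(z)$ in place of $m$ and $w_B$.

\begin{lem}
\label{macro}
Assume \textbf{\emph{A1}} and \textbf{\emph{A2}}, and fix $z \in \HH$. Let $a$ and $c$ be independent uniform indices, independent of $\sigma$.
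\begin{enumerate}
\item We have $\|B\|^2 = o(N)$. In $L^1$, $B_{ac} \to 0$ and $(B^j)_{aa} \to \int x^j \mu_B(dx)$ for $j = 1, 2$.
\item If $f$ and $g$ are continuous and of at most linear growth, then in $L^1$
\[
\big( f(B_\sigma) G g(B_\sigma) \big)_{aa} \to \int \frac{f(x) g(x)}{x - w_B(z)} \, \mu_B(dx), \qquad \big( f(B_\sigma) G g(B_\sigma) \big)_{ac} \to 0 .
\]
In particular, $K_{aa}(z) \to K_*(z)$ in $L^1$.
\item In probability,
\[
\frac1N \log \left| \frac{\det (H - z)}{\det (A - w_A(z)) \det (B - w_B(z))} \right| \to \log |m(z)| .
\]
\end{enumerate}
\end{lem}

\begin{definition}
\label{slow}
Let $\chi_r(x) = \max \{ -r, \min \{ x, r \} \}$. A sequence $\eta_N \to 0$ is \emph{slow} if $1 + \|B\|^2 = o(N \eta_N)$ and if the limits in Lemma \ref{macro}(2) hold at $z_N = E_0 + \ii \eta_N$, with $w_B$ in place of $w_B(z)$, for all $f, g \in \{ 1, x, \chi_r, x - \chi_r : r = 1, 2, \ldots \}$.
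\end{definition}

By a diagonal argument, a sequence $\eta_N = 1/j(N) \to 0$ is slow whenever $N$ is large enough in terms of $j(N)$. Therefore, if a nonnegative quantity $q(N, \eta_N)$ tends to $0$ for all slow sequences, then
\begin{equation}
\label{iterated}
\lim_{j \to \infty} \limsup_{N \to \infty} q(N, 1/j) = 0 .
\end{equation}

\subsection{Outline}

The proof has three parts.
\begin{enumerate}
\item An approximate eigenvector can be recorded in the labels of $A$ or in those of $B$. Together the two records reveal much about $\sigma$, so their entropies must be large. A heat flow gives a matching upper bound (Section \ref{Entropy}). Equality forces the eigenvector to be Gaussian (Section \ref{Equality}).
\item To prove the local law, we move $z$ toward the real line along a Brownian path and stop if $\Im G_{aa}$ becomes small for many $a$. At the stopping point, Theorem \ref{gaussian} and Lemma \ref{switching} make a certain bounded analytic function asymptotically nonnegative. Its mean is asymptotically zero, so it must vanish (Section \ref{ProofLocal}).
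\item At a real energy, the limit of $M_J$ is invariant in law under rotations and under $\mathcal{T}$. These generate a special unitary group, which relates the limit to the COE. Its large eigenvalues recover the eigenvalues of $H$ (Section \ref{Universality}).
\end{enumerate}

\section{The Entropy Estimates}
\label{Entropy}

In this section and the next, we suppose that Theorem \ref{gaussian} is false and pass to subsequences freely. Then, with probability bounded below, some admissible $x$ has $\widehat{\mu}_x$ at a distance bounded below from $\mathcal{G}_k$. After discarding a set of permutations of vanishing probability, we may assume that the limits in Lemma \ref{macro} for $K_{aa}$ (in mean over $a$) and for the determinant hold uniformly in $\sigma$, at $z = E_0 + \ii \eta$ for each rational $\eta > 0$.

The laws with second moment at most $C$ form a compact set. The pigeonhole principle therefore yields a law $\mu \notin \mathcal{G}_k$, sets $\mathcal{P}_N$ of $N! \, e^{-o(N)}$ such permutations, and an admissible $x = x(\sigma)$ for each $\sigma \in \mathcal{P}_N$, with $\widehat{\mu}_x \to \mu$ uniformly. \emph{In Sections \ref{Entropy} and \ref{Equality}, $\sigma$ is uniform on $\mathcal{P}_N$.} We will reach a contradiction by showing that $\mu \in \mathcal{G}_k$.

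Let $\gamma_t$ be the law on $\R^{2 \times k}$ with independent $\mathcal{N}(0, t\Sigma)$ columns. Set $\nu_t = \mu * \gamma_{1+t}$ and $\nu = \nu_0$, and identify these laws with their densities. We write $h$ for differential entropy, $\Ent$ for Shannon entropy, and $h_2$ for the binary entropy function. For a vector or matrix $x$ with $N$ rows, put
\[
\iota_a(x) = \begin{bmatrix} x_a \\ ((E_0 - A) x)_a \end{bmatrix}, \qquad \iota_a'(x) = \begin{bmatrix} x_a \\ (Bx)_a \end{bmatrix} .
\]
Finally, let $D_N = \log | \det (A - w_A) \det (B - w_B) | + N \log |m|$.

\subsection{The Lower Bound}

\begin{prop}
\label{lower}
There are random $U, V \in \R^{N \times k}$, coupled with $\sigma$, whose laws are finite mixtures of nondegenerate Gaussians, and for which $Y_a = \iota_a(U)$ and $Y_b' = \iota_b'(V)$ satisfy the following.
\begin{enumerate}
\item $\E \sum_a ( |Y_a|^2 + |Y_a'|^2 ) = O(N)$ and $\E \sum_a | Y_a - Y'_{\sigma(a)} |^2 = o(N)$.
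\item The empirical laws of $(Y_a)$ and $(Y_b')$ converge to $\nu$ in probability.
\item $h(U) + h(V) \ge N h(\nu) - k D_N - o(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small rational $\eta > 0$, and let $z = E_0 + \ii \eta$. Given $\sigma$, let $\xi \in \R^{N \times k}$ have independent $\mathcal{N}(0, \Im G(z))$ columns. Let $n \in \R^{N \times k}$ be an independent standard Gaussian matrix. Define
\[
U = x + \xi, \qquad V_{\sigma(a)} = U_a + \eta n_a .
\]
By Lemma \ref{macro}, $\E ( \|U\|^2 + \|B_\sigma U\|^2 ) = O(N)$ for large $N$, with a constant independent of $\eta$. The two rows of $Y'_{\sigma(a)} - Y_a$ are the $a$-th rows of $\eta n$ and of $(H - E_0) U + \eta B_\sigma n$. Since $(H - E_0)^2 \, \Im G(z) \le \eta$,
\begin{equation}
\label{mismatch}
\E \| \eta n \|^2 = k N \eta^2, \qquad \E \| (H - E_0) U + \eta B_\sigma n \|^2 \le k N \eta + O(N \eta^2) + o(N) .
\end{equation}

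Given $\sigma$, the array $(Y_b')$ is Gaussian, and its covariance has operator norm at most $(1 + \|B\|^2)(\eta^{-1} + \eta^2) = o(N)$. By Lemma \ref{macro}, the covariance of each column of $Y_b'$ converges, in mean over $b$, to a matrix $\Sigma_\eta = \Im K_*(z) + O(\eta^2)$. The Gaussian Poincar\'e inequality then shows that the empirical law of $(Y_b')$ converges in probability to $\nu^\eta = \mu * \mathcal{N}(0, \Sigma_\eta)^{\otimes k}$. As $\eta \to 0$, the densities $\nu^\eta$ converge pointwise to $\nu$, and they are bounded and have bounded second moments. Hence $h(\nu^\eta) \to h(\nu)$.

Since $\det \Im G(z) = \eta^N |\det (H - z)|^{-2}$, we have
\begin{equation}
\label{conditional}
h(U, V \mid \sigma) = k N \log (2 \pi e \eta^{3/2}) - k \, \E \log | \det (H - z) | .
\end{equation}

We next bound $\Ent (\sigma \mid U, V)$. Let $\varphi$ be the density on $\R^{2 \times k}$ with independent centered Gaussian entries, of variance $\eta^2$ in the first row and $\eta$ in the second. Put $q(y) = N^{-1} \sum_a \varphi(Y_a - y)$. Give the indices $b$ independent uniform marks $t_b \in [0,1]$, and reveal the values $\sigma^{-1}(b)$ in decreasing order of the marks. When $b$ is reached, the unused indices are those $a$ with $t_{\sigma(a)} \le t_b$. We compare the conditional law of $\sigma^{-1}(b)$ with the law on unused indices that is proportional to $\varphi(Y_a - Y_b')$. The chain rule and Gibbs' inequality give
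\[
\Ent (\sigma \mid U, V) \le - \sum_a \E \log \varphi (Y_a - Y'_{\sigma(a)}) + \sum_b \E \log \sum_{a : \, t_{\sigma(a)} \le t_b} \varphi (Y_a - Y_b') .
\]
By \eqref{mismatch}, the first term is at most $k N \log (2 \pi e \eta^{3/2}) + O(N \eta) + o(N)$. In the second term we apply Jensen's inequality to the marks other than $t_b$. For any $\epsilon \in (0,1)$, the $b$-th summand is then at most
\[
\E \int_0^1 \log \big( \|\varphi\|_\infty + t N q(Y_b') \big) \, dt \le \int_0^1 \log \big( tN + \epsilon^{-1} \|\varphi\|_\infty \big) \, dt + \E \log \big( \epsilon + q(Y_b') \big) .
\]
The integral on the right is $N^{-1} \log N! + o(1)$.

For fixed $\epsilon$ and $\eta$, the functions $\log (\epsilon + q)$ are uniformly bounded and Lipschitz. We may therefore replace the empirical law of $(Y_b')$ by $\nu^\eta$ when summing the last term over $b$. For any ball $\mathcal{B}$, the bounds $\log u \le u - 1$ and $\int q = 1$ give
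\[
\int \nu^\eta \log (\epsilon + q) \le \int_{\mathcal{B}} \nu^\eta \log \nu^\eta + \epsilon |\mathcal{B}| + \big( 1 + \log (1 + \|\varphi\|_\infty) \big) \, \nu^\eta (\mathcal{B}^c) .
\]
Let $N \to \infty$, then $\epsilon \to 0$, and then let $\mathcal{B}$ exhaust the space. We obtain
\begin{equation}
\label{permutation}
\Ent (\sigma \mid U, V) \le \log N! + k N \log (2 \pi e \eta^{3/2}) - N h(\nu^\eta) + O(N \eta) + o(N) .
\end{equation}

Now $h(U) + h(V) \ge h(U,V) = h(U, V \mid \sigma) + \Ent (\sigma) - \Ent (\sigma \mid U, V)$, and $\Ent (\sigma) = \log N! - o(N)$. So \eqref{conditional} and \eqref{permutation} imply
\[
h(U) + h(V) \ge N h(\nu^\eta) - k \, \E \log | \det (H - z) | - O(N \eta) - o(N) .
\]
The functions $N^{-1} \log |\det (A - w)|$ and $N^{-1} \log |\det (B - w)|$ are locally Lipschitz on $\HH$, uniformly in $N$. Lemma \ref{macro}(3) thus shows that $N^{-1} ( \E \log |\det (H-z)| - D_N )$ vanishes as $N \to \infty$ and then $\eta \to 0$. The proposition follows by letting $\eta$ tend to $0$ sufficiently slowly with $N$.
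\end{proof}

\subsection{The Heat Flow}
\label{Heat}

We describe the construction for $A$. The one for $B$ is the same, with $V, \iota', Y'$ in place of $U, \iota, Y$ and with the letters $A$ and $B$ exchanged.

Let $R = (A - w_A)^{-1}$ and $v_c = (\Im w_A)^{1/2} R e_c$, so that $\sum_c v_c v_c^* = \Im R$. Define the symmetric array $\omega_{ac} = (\Im w_A / \Im w_B)^{1/2} R_{ac} / m$ for $a \ne c$, and set $\omega_{aa} = 0$. The identity $(E_0 - A) R = (E_0 - w_A) R - \Id$ gives
\begin{equation}
\label{iota}
\iota_a (v_c) = \omega_{ac} \, p_B \qquad (c \ne a) .
\end{equation}
Moreover, $\sum_c |R_{ac}|^2 = \Im R_{aa} / \Im w_A$ and $\sum_c R_{ac}^2 = (R^2)_{aa}$. By homogeneity, the following bounded quantities therefore converge in mean over $a$:
\begin{equation}
\label{rows}
\iota_a (v_a) \to p_A, \qquad \sum_c |\omega_{ac}|^2 \to 1, \qquad \sum_c \omega_{ac}^2 \to \kappa_A := \frac{\Im w_A}{\Im w_B} \cdot \frac{m_A'(w_A) - m^2}{m^2} .
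\end{equation}
Condition \eqref{regular} says that $\kappa_A \kappa_B \ne 1$.

Let $\Xi \in \R^{N \times k}$ have independent $\mathcal{N}(0, \Im R)$ columns and be independent of everything else. Set $U(t) = U + \sqrt{t} \, \Xi$ and $Y_a(t) = \iota_a (U(t))$. Each column of $\iota_a(\Xi)$ has covariance $\sum_c \iota_a(v_c) \iota_a(v_c)^*$. By \eqref{iota}, \eqref{rows}, and \eqref{sigma}, this converges to $\Sigma$ in mean over $a$. Hence the law of $Y_a(t)$, averaged over $a$, converges to $\nu_t$.

We write $\nabla_i$ for the gradient in the $i$-th column and a dot for the bilinear product. If $\varrho_t$ is the density of $U(t)$, define $\zeta_a \in \C^k$ and $\phi_A : \R^{2 \times k} \to \C^k$ by
\[
\zeta_{a,i} = - v_a \cdot \nabla_i \log \varrho_t \big( U(t) \big), \qquad \phi_{A,i} = - p_A \cdot \nabla_i \log \nu_t .
\]
The next proposition says that $\zeta_a$ is nearly a function of $Y_a(t)$ alone.

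\begin{prop}
\label{score}
There are $t > 0$ and a subsequence such that, for every smooth compactly supported $\phi : \R^{2 \times k} \to \C^k$,
\[
\lim_{N \to \infty} \frac1N \sum_a \E \big| \zeta_a - \phi (Y_a(t)) \big|^2 = \| \phi - \phi_A \|_{L^2(\nu_t)}^2 ,
\]
and the same holds for $B$.
\end{prop}

\begin{proof}
Set $\mathcal{J}_A(t) = N^{-1} \sum_a \E |\zeta_a|^2$ and $\mathcal{I}_A(t) = \| \phi_A \|^2_{L^2(\nu_t)}$. Integration by parts gives
\[
\E \big[ \zeta_{a,i} \, \overline{\phi_i} (Y_a(t)) \big] = \E \big[ \iota_a(v_a) \cdot \nabla_i \overline{\phi_i} (Y_a(t)) \big] .
\]
The average of the right side over $a$ tends to $\int p_A \cdot \nabla_i \overline{\phi_i} \, d\nu_t = \int \phi_{A,i} \overline{\phi_i} \, d\nu_t$. Expanding the square, we find that
\begin{equation}
\label{square}
\frac1N \sum_a \E \big| \zeta_a - \phi (Y_a(t)) \big|^2 = \mathcal{J}_A(t) - \mathcal{I}_A(t) + \| \phi - \phi_A \|_{L^2(\nu_t)}^2 + o(1) .
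\end{equation}
In particular, $\liminf_N \mathcal{J}_A(t) \ge \mathcal{I}_A(t)$ for every $t$, and likewise for $B$.

De Bruijn's identity gives $\partial_t h(U(t)) = N \mathcal{J}_A(t) / 2$ and $\partial_t h(V(t)) = N \mathcal{J}_B(t) / 2$. By the formula for $\Sigma$ in \eqref{sigma}, it also gives $\partial_t h(\nu_t) = (\mathcal{I}_A(t) + \mathcal{I}_B(t)) / 2$.

We compare the entropies at a large time $T$. We have $(\Im R)^{-1} = |A - w_A|^2 / \Im w_A$, and $\E \| (A - w_A) U \|^2 = O(N)$ by Proposition \ref{lower}(1). Gibbs' inequality with respect to the law of $\sqrt{T} \, \Xi$ yields
\[
h(U(T)) \le \frac{kN}{2} \log (2 \pi e T \, \Im w_A) - k \log | \det (A - w_A) | + O(N/T) ,
\]
and similarly for $V(T)$. On the other hand, $h(\nu_T) \ge h(\gamma_T) = k \log (2 \pi e T) + \frac{k}{2} \log \det \Sigma$. The formula for $\det \Sigma$ in \eqref{sigma} now shows that
\[
h(U(T)) + h(V(T)) \le N h(\nu_T) - k D_N + O(N/T) .
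\]
Subtracting the bound in Proposition \ref{lower}(3), we get
\[
\limsup_{N \to \infty} \int_0^T (\mathcal{J}_A + \mathcal{J}_B) \, dt \le \int_0^T (\mathcal{I}_A + \mathcal{I}_B) \, dt + O(1/T) .
\]
Apply Fatou's lemma and let $T \to \infty$. It follows that $\liminf_N (\mathcal{J}_A + \mathcal{J}_B) = \mathcal{I}_A + \mathcal{I}_B$ for almost every $t$. For one such $t$, we have $\mathcal{J}_A \to \mathcal{I}_A$ and $\mathcal{J}_B \to \mathcal{I}_B$ along a subsequence. The proposition now follows from \eqref{square}.
\end{proof}

\section{Proof of Theorem \ref{gaussian}}
\label{Equality}

Fix $t$ as in Proposition \ref{score}. Since $|\log \nu_t(y)| = O(1 + |y|^2)$, the function $u = (- \log \nu_t) * \gamma_t$ is smooth and of at most quadratic growth. For $i, j \in [k]$, let $Q_{ij} = \nabla_i \nabla_j^T u$ be the $2 \times 2$ blocks of its Hessian, so that $Q_{ji} = Q_{ij}^T$. Define
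\[
f_{ij} = p_A^T Q_{ij} \, p_B, \qquad g_{ij} = p_A^T Q_{ij} \, \overline{p_B} .
\]
Exchanging $A$ and $B$ turns these functions into $f_{ji}$ and $\overline{g_{ji}}$, respectively.

Choose a pair $(a,c)$ with probability proportional to $|\omega_{ac}|^2$, independently of $U$. Along a subsequence, $(Y_a, Y_c, \omega_{ac} / \overline{\omega_{ac}})$ converges in law to a triple $(\mathsf{Y}_1, \mathsf{Y}_2, \mathsf{u})$. By \eqref{rows}, both $\mathsf{Y}_1$ and $\mathsf{Y}_2$ have law $\nu$, and $\E \mathsf{u} = \kappa_A$. We call $(\mathsf{Y}_1, \mathsf{Y}_2)$ the \emph{$A$-pair}, and we define the \emph{$B$-pair} in the same way.

\begin{lem}
\label{pair}
Almost surely, $f_{ij}(\mathsf{Y}_1) = f_{ji}(\mathsf{Y}_2)$ and $g_{ij}(\mathsf{Y}_1) = \mathsf{u} \, \overline{g_{ji}(\mathsf{Y}_2)}$. The same holds with $A$ and $B$ exchanged.
\end{lem}

\begin{proof}
Let $\E_\Xi$ denote expectation over $\Xi$ alone. The $N \times N$ matrices $\mathcal{H}_{ij} = - \E_\Xi \nabla_i \nabla_j^T \log \varrho_t (U(t))$ are real and satisfy $\mathcal{H}_{ji} = \mathcal{H}_{ij}^T$. Hence
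\begin{equation}
\label{symmetry}
v_a^T \mathcal{H}_{ij} v_c = v_c^T \mathcal{H}_{ji} v_a, \qquad v_a^T \mathcal{H}_{ij} \overline{v_c} = \overline{ v_c^T \mathcal{H}_{ji} \overline{v_a} } .
\end{equation}
Let $F$ be a smooth function of $U(t)$ whose gradient has polynomial growth. Bessel's inequality for its projection onto the linear functions of $\Xi$ reads
\[
t \sum_{c,j} | v_c \cdot \E_\Xi \nabla_j F |^2 = t \sum_{c,j} | \overline{v_c} \cdot \E_\Xi \nabla_j F |^2 \le \E_\Xi |F|^2 .
\]
Apply this to $F = \zeta_{a,i} - \phi_i(Y_a(t))$, keep the terms with $c \ne a$, use \eqref{iota}, and average over $a$. In the terms involving $\phi$, the covariance of each column of $\iota_a(\Xi)$ may be replaced by $\Sigma$ at a cost of $o(1)$. With $f^\phi_{ij} = p_B \cdot \nabla_j (\phi_i * \gamma_t)$, Proposition \ref{score} gives
\[
\limsup_{N \to \infty} \frac1N \sum_{a \ne c} \E \big| v_a^T \mathcal{H}_{ij} v_c - \omega_{ac} f^\phi_{ij} (Y_a) \big|^2 \le t^{-1} \| \phi - \phi_A \|^2_{L^2(\nu_t)} .
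\]
By \eqref{symmetry}, it follows that $\E | f^\phi_{ij} (\mathsf{Y}_1) - f^\phi_{ji} (\mathsf{Y}_2) |^2 \le 4 t^{-1} \| \phi - \phi_A \|^2_{L^2(\nu_t)}$.

Since $\nu_t = \nu * \gamma_t$, Gaussian integration by parts shows that $\phi \mapsto \nabla (\phi * \gamma_t)$ is bounded from $L^2(\nu_t)$ to $L^2(\nu)$. Thus $f_{ij}^\phi \to f_{ij}$ in $L^2(\nu)$ as $\phi \to \phi_A$, and the first identity follows. The second is obtained in the same way, using $\overline{v_c}$ in place of $v_c$.
\end{proof}

The next lemma is the only place where \textbf{A3} is used.

\begin{lem}
\label{constant}
If $F : \R^{2 \times k} \to \R$ is continuous and $F(\mathsf{Y}_1) = F(\mathsf{Y}_2)$ almost surely, for both the $A$-pair and the $B$-pair, then $F$ is constant.
\end{lem}

\begin{proof}
Suppose not. Since $\nu$ has full support, there is a level $\theta$ with $\nu(F = \theta) = 0$ and $p = \nu(F < \theta) \in (0,1)$. Let $S = \{ a : F(Y_a) < \theta \}$ and $S' = \sigma(S)$. Then $|S|/N \to p$ in probability. Given $S$ and $S'$, there are at most $|S|! \, (N - |S|)!$ choices of $\sigma$. Therefore
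\begin{equation}
\label{sets}
\Ent (S) + \Ent (S') \ge N h_2(p) - o(N) .
\end{equation}

Let $\epsilon_{ac}$ be the probability that $S$ contains exactly one of $a$ and $c$. The hypothesis gives $\sum_{a,c} |\omega_{ac}|^2 \epsilon_{ac} = o(N)$. The corresponding bound holds for $S'$ and $B$, because by Proposition \ref{lower} the set $S'$ differs from $\{ b : F(Y_b') < \theta \}$ in $o(N)$ elements on average.

Set $r_a = \sum_c |\omega_{ac}|^2$, and ignore the $o(N)$ indices with $r_a < 1/2$. For each remaining $a$, draw $c_1$ and $c_2$ independently with probabilities $|\omega_{ac}|^2 / r_a$. Let $q_a = \PP (c_1 \ne c_2)$ and $p_a = \PP (a \in S)$. Reveal the indicators of $S$ in a uniformly random order. If $c_i$ precedes $a$, then the conditional entropy of the $a$-th indicator is at most $h_2(\epsilon_{a c_i})$. The index $a$ precedes both $c_1$ and $c_2$ with probability $1/2$ if they coincide and $1/3$ if they do not. The chain rule gives
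\[
\Ent (S) \le \sum_a \Big( \frac12 - \frac{q_a}{6} \Big) h_2(p_a) + o(N) ,
\]
and there is a corresponding bound for $S'$. In both bounds the average of the $p_a$ tends to $p$. Since $h_2$ is strictly concave, comparison with \eqref{sets} forces $p_a \to p$ in mean, and then $\sum_a q_a = o(N)$, for both $A$ and $B$.

We have $\max_c |\omega_{ac}|^2 \ge (1 - q_a) r_a$. The pairs $\{a, c\}$ with $|\omega_{ac}|^2 > \max \{ r_a, r_c \} / 2$ are disjoint, and by \eqref{rows} they carry all but $o(N)$ of $\sum_{a,c} |\omega_{ac}|^2$. So $R$ is within $o(\sqrt{N})$, in Hilbert-Schmidt norm, of its block diagonal part for a partition into sets of size at most two. This property passes to polynomials in $R$ and $R^*$, and then to $(A - \ii)^{-1}$ by the Stone-Weierstrass theorem. Thus $A$ is asymptotically a matching, and so is $B$. This contradicts \textbf{A3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaussian}]
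By Lemmas \ref{pair} and \ref{constant}, each $f_{ii} = (p_A \cdot \nabla_i)(p_B \cdot \nabla_i) u$ is constant. Since $w_A$ and $w_B$ are not real, $(p_A \cdot \xi)(p_B \cdot \xi) \ne 0$ for every nonzero $\xi \in \R^2$. Hence the Fourier transform of the tempered distribution $u$ is supported where the $i$-th column vanishes. This holds for every $i$, so it is supported at the origin. The same is then true for $\log \nu_t$, which is therefore a polynomial, of degree at most two by its growth. Thus $\nu_t$ is Gaussian, and the $Q_{ij}$ are the constant blocks of its inverse covariance.

Taking expectations in Lemma \ref{pair}, we get $f_{ij} = f_{ji}$, $g_{ij} = \kappa_A \overline{g_{ji}}$, and $\overline{g_{ji}} = \kappa_B g_{ij}$. Since $\kappa_A \kappa_B \ne 1$, every $g_{ij}$ vanishes.

Let $\Pi$ be the matrix with columns $p_A$ and $p_B$, so that $\Sigma = \Pi \Pi^*$. The equations $g_{ij} = g_{ji} = 0$ say that $\Pi^* Q_{ij} \Pi = \Pi^{-1} \Sigma Q_{ij} \Pi$ is diagonal. So $p_A$ and $p_B$ are eigenvectors of $\Sigma Q_{ij}$, say with eigenvalues $s_A$ and $s_B$. The equation $f_{ij} = f_{ji}$ becomes $(s_A - s_B) \, p_A^T \Sigma^{-1} p_B = 0$. The vectors $p_A$ and $p_B$ are orthonormal for the Hermitian form $\Sigma^{-1}$, and $\overline{p_A}$ is not a multiple of $p_A$. Hence $p_A^T \Sigma^{-1} p_B \ne 0$, so $s_A = s_B$ and $Q_{ij}$ is a multiple of $\Sigma^{-1}$.

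Therefore $\nu_t \in \mathcal{G}_k$. Dividing characteristic functions shows that $\mu \in \mathcal{G}_k$, which is a contradiction.
\end{proof}

\section{Proof of the Local Law}
\label{ProofLocal}

In this section we prove Theorem \ref{local}, and $\sigma$ is again uniform among all permutations. Let $Z_t$ be an independent planar Brownian motion started at $z_N = E_0 + \ii \eta_N$. Let $T$ be the first time at which $\Im Z_t = L_N / N$. By Brownian scaling, $\sup_{t \le T} |Z_t - E_0| \to 0$ in probability.

\subsection{Estimates at a Stopping Time}

\begin{lem}
\label{stopped}
Let $\tau \le T$ be a stopping time for $Z$, which may also depend on $\sigma$ and on independent auxiliary randomness. Let $a$ and $c$ be uniform indices, independent of each other and of all of these.
\begin{enumerate}
\item $N^{-1} \Tr \Im K(Z_\tau)$ and $K_{aa}(Z_\tau)$ are tight.
\item $K_{ac}(Z_\tau) \to 0$ in probability.
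\item Every limit in law of the random measure $N^{-1} \sum_b \delta_{\Im K_{bb}(Z_\tau)}$ is almost surely a point mass at $\mathsf{y} \Sigma$, for some random $\mathsf{y} \ge 0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f$ is analytic on $\HH$ and $\Im f \ge 0$, then $\Re \sqrt{- \ii f}$ is harmonic and lies between $|f/2|^{1/2}$ and $|f|^{1/2}$. Let $F$ be a symmetric analytic $2 \times 2$ matrix with $\Im F \ge 0$, independent of $Z$. Optional stopping and polarization give
\begin{equation}
\label{kolmogorov}
\E \| F(Z_\tau) \|^{1/2} \le C \, \E \| F(z_N) \|^{1/2}
\end{equation}
for an absolute constant $C$. Likewise $\E \Tr \Im K(Z_\tau) \le \E \Tr \Im K(z_N) = O(N)$. This proves (1).

For (2), since $(B_\sigma)_{ac} \to 0$, it suffices to treat $(f(B_\sigma) G(Z_\tau) g(B_\sigma))_{ac}$ for $f, g \in \{1, x\}$. Write $x = \chi_r + (x - \chi_r)$. If $|f|, |g| \le r$, then by Ward's identity the mean square of this entry over $a$ and $c$ is at most
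\[
\frac{r^4}{N^2} \Tr G(Z_\tau) G(Z_\tau)^* \le \frac{r^4}{L_N} \cdot \frac1N \Tr \Im G(Z_\tau) ,
\]
which tends to $0$ in probability.

Now let $f = x - \chi_r$ and $g \in \{ 1, \chi_r, x \}$, and put $\epsilon_r^2 = r^{-1} + \int f^2 d\mu_B$. Let $F$ be the matrix of the bilinear form $G$ on the two vectors $\epsilon_r^{-1} f(B_\sigma) e_a$ and $g(B_\sigma) e_c$. Since $\eta_N$ is slow and $\Im w_B > 0$, the quantity $\limsup_N \E \| F(z_N) \|$ is bounded uniformly in $r$. By \eqref{kolmogorov}, the entry in question is $O(\epsilon_r)$ in probability. Letting $r \to \infty$ proves (2).

For (3), given $\sigma$ and $Z_\tau$, let $x$ have law $\mathcal{N}(0, \Im G(Z_\tau))$. The conditional mean of $\|x\|^2 + \|B_\sigma x\|^2$ is $\Tr \Im K(Z_\tau)$, and that of $\| (H - \Re Z_\tau) x \|^2$ is at most $N \Im Z_\tau$. By (1) and Theorem \ref{gaussian}, the distance from $\widehat{\mu}_x$ to $\mathcal{G}_1$ tends to $0$ in probability.

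The pairs $(x_a, (B_\sigma x)_a)$ are centered Gaussians with cross-covariances $\Im K_{ac}(Z_\tau)$. By (2), the conditional variance of the characteristic function of $\widehat{\mu}_x$ at any point tends to $0$. So, if $\Lambda$ is a limit of the measures in (3), then the mixture $\int \mathcal{N}(0, S) \Lambda(dS)$ belongs to $\mathcal{G}_1$ almost surely. This means that, for some $\mathsf{y} \ge 0$,
\[
\int e^{- s \, \xi^T S \xi} \Lambda (dS) = e^{- s \mathsf{y} \, \xi^T \Sigma \xi} \qquad (s \ge 0, \ \xi \in \R^2) .
\]
Uniqueness of Laplace transforms gives $\Lambda = \delta_{\mathsf{y} \Sigma}$.
\end{proof}

\subsection{Choice of the Stopping Time}

We need a stopping time that keeps $\mathsf{y}$ positive and is insensitive to a transposition. Define
\[
s(z) = \frac1N \sum_b \min \Big\{ 1, \frac{\Im G_{bb}(z)}{\Im m} \Big\} .
\]
Let $t_0 = 0$, and let $t_{j+1}$ be the first time after $t_j$ at which $|Z_t - Z_{t_j}| = \frac12 \Im Z_{t_j}$. Let $\vartheta$ be an independent uniform point of $[1/4, 1/2]$. We define $\tau$ to be the minimum of $T$ and the first $t_j$ with $s(Z_{t_j}) < \vartheta$. Let $\widetilde{s}$ and $\widetilde{\tau}$ be the same objects for $\sigma \circ (a \, c)$, built from the same $Z$ and $\vartheta$.

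\begin{lem}
\label{tau}
With probability tending to $1$, we have $s(Z_\tau) \ge 1/12$ and $\widetilde{\tau} = \tau$.
\end{lem}

\begin{proof}
Since $s(z_N) \to 1$, we may assume that $\tau > 0$. At the last $t_j < \tau$ we have $s(Z_{t_j}) \ge 1/4$. By Harnack's inequality, each $\Im G_{bb}$ decreases by a factor of at most $3$ between $t_j$ and $\tau$. This gives the first claim.

The difference $G - \widetilde{G}$ has rank at most $2$ and norm at most $2 / \Im z$. Hence $|s(z) - \widetilde{s}(z)| \le 4 / (N \, \Im z \, \Im m)$. If $\widetilde{\tau} \ne \tau$, then $\vartheta$ lies between $s(Z_{t_j})$ and $\widetilde{s}(Z_{t_j})$ for some $t_j < T$. Writing $y_j = \Im Z_{t_j}$, we get
\[
\PP (\widetilde{\tau} \ne \tau) \le \frac{16}{N \Im m} \, \E \sum_{j : \, t_j < T} \frac{1}{y_j} .
\]
The conditional mean of $1/y_{j+1}$, given the path up to time $t_j$, is $2 / (\sqrt3 \, y_j)$. Moreover, $1/y_j \le 2N / L_N$ up to and including the first $j$ with $t_j \ge T$. Optional stopping gives $(2/\sqrt3 - 1) \, \E \sum_{t_j < T} 1/y_j \le 2N / L_N$. Thus $\PP (\widetilde{\tau} \ne \tau) = O(1/L_N)$.
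\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $J = \{a, c\}$. By Lemmas \ref{stopped} and \ref{tau}, along a subsequence of any given subsequence, $K_J(Z_\tau)$ converges in law to a block diagonal matrix $\mathsf{K} = \mathsf{K}_1 \oplus \mathsf{K}_2$ with
\[
\Im \mathsf{K}_1 = \Im \mathsf{K}_2 = \mathsf{y} \Sigma, \qquad \mathsf{y} \ge 1/12 .
\]
In the basis $(e_a \mp e_c)/\sqrt2$, the blocks of $\mathsf{K}$ are $\alpha = \gamma = (\mathsf{K}_1 + \mathsf{K}_2)/2$ and $\beta = (\mathsf{K}_1 - \mathsf{K}_2)/2$. Here $\beta$ is real and $\Im \alpha > 0$, so the map \eqref{blocks} is continuous at $\mathsf{K}$. The transposition preserves the joint law of $(\sigma, a, c)$, and $\widetilde{\tau} = \tau$ with high probability. By Lemma \ref{switching}, the image $\widetilde{\mathsf{K}}$ of $\mathsf{K}$ under \eqref{blocks} therefore has the same law as $\mathsf{K}$.

Since $\Im (\alpha^{-1}) < 0$, we have $\Im \widetilde{\gamma} = \Im \gamma - \beta^T \Im (\alpha^{-1}) \beta \ge \Im \gamma$, with equality only if $\beta = 0$. Equality in law forces $\beta = 0$ almost surely, so $\widetilde{\gamma} = \gamma = \alpha = \mathsf{K}_1$. Since $\alpha = \gamma$ almost surely, also $\widetilde{\alpha} = \widetilde{\gamma}$. Then \eqref{blocks} gives $\det \mathsf{K}_1 = -1/4$.

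For a real symmetric $2 \times 2$ matrix $S$ and $y > 0$, the determinant of $S + \ii y \Sigma$ is real exactly when $\Tr \Sigma^{-1} S = 0$. This applies to both $\mathsf{K}_1$ and $K_*$. Hence the limit $\mathsf{M}$ of $M_{\{a\}}(Z_\tau)$, defined in \eqref{mj}, is the sum of $\ii \mathsf{y} \Id$ and a real symmetric matrix of trace zero. Let $\pm \mathsf{r}$ be the eigenvalues of the latter.

The function $\Phi = \det \big[ (M_{\{a\}} - \ii)(M_{\{a\}} + \ii)^{-1} \big]$ is analytic on $\HH$ and bounded by $1$, and $\Phi(z_N) \to 0$ in probability. Optional stopping gives
\[
0 = \lim_{N \to \infty} \E \Phi (Z_\tau) = \E \left[ \frac{\mathsf{r}^2 + (\mathsf{y} - 1)^2}{\mathsf{r}^2 + (\mathsf{y} + 1)^2} \right] .
\]
So $\mathsf{M} = \ii \Id$, which means that $K_{aa}(Z_\tau) \to K_*$ in probability.

In particular $s(Z_\tau) \to 1$. Since $\tau < T$ would imply $s(Z_\tau) < 1/2$, we have $\tau = T$ with probability tending to $1$. Finally, $\Re Z_T$ is independent of $\sigma$ and has the Cauchy law with center $E_0$ and scale $\eta_N - L_N/N \ge \eta_N/2$. The density of $E$ is at most twice that of $\Re Z_T$. Together with Lemma \ref{stopped}(2), this proves the theorem.
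\end{proof}

\section{Universality of Local Statistics}
\label{Universality}

Fix a slow sequence $\eta_N$, and let $E$ be as in Theorem \ref{local}. Write $P_\eta(x) = \pi^{-1} \eta / (x^2 + \eta^2)$, $\rho_0 = \rho(E_0)$, and
\[
x_\ell = N \rho_0 (\lambda_\ell - E), \qquad g_\ell(a) = (N \Im m)^{1/2} \, \Sigma^{-1/2} \begin{bmatrix} \psi_\ell(a) \\ (B_\sigma \psi_\ell)(a) \end{bmatrix}, \qquad z^L = E + \frac{\ii L}{N \rho_0} .
\]
Since $N \eta_N \to \infty$, we have for any fixed bounded interval $\mathcal{W}$, uniformly in $\ell$ and $\sigma$, that
\begin{equation}
\label{window}
\PP (x_\ell \in \mathcal{W} \mid \sigma) = \big( 1 + o(1) \big) \frac{|\mathcal{W}|}{N \rho_0} P_{\eta_N} (\lambda_\ell - E_0) .
\end{equation}
Also $\sum_\ell P_{\eta_N} (\lambda_\ell - E_0) = \pi^{-1} \Tr \Im G(z_N)$. Hence the expected number of $x_\ell$ in $\mathcal{W}$ tends to $|\mathcal{W}|$. Similarly, the Poisson formula and Harnack's inequality show that, for fixed $L$ and uniform $a$,
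\begin{equation}
\label{mean}
\lim_{N \to \infty} \E \, \Im K_{aa} (z^L) = \Sigma .
\end{equation}

\subsection{The Eigenvectors}

\begin{lem}
\label{marks}
Fix $W > 0$. The distance between the empirical law, over $a \in [N]$, of $(g_\ell(a))_{\ell : |x_\ell| \le W}$ and the standard Gaussian law of the same dimension tends to $0$ in probability.
\end{lem}

\begin{proof}
By \eqref{window}, $\E \sum_{|x_\ell| \le W} (1 + \| B_\sigma \psi_\ell \|^2) = O( N^{-1} \E \Tr \Im K(z_N) ) = O(1)$. Also $E \to E_0$ in probability. So Theorem \ref{gaussian} applies to the matrix with columns $\sqrt{N} \psi_\ell$, $|x_\ell| \le W$. Each limit of its empirical law is Gaussian, with column covariances of the form $C_{\ell \ell'} \Sigma$. We must show that the mean is zero and that $C_{\ell \ell'} \Im m = \mathbf{1}_{\ell = \ell'}$.

Let $\mathbf{e} = N^{-1/2} (1, \ldots, 1)$. The empirical mean of the $\ell$-th column is $(\psi_\ell \cdot \mathbf{e}, \psi_\ell \cdot B_\sigma \mathbf{e})$. The sum of its squared norm over all $\ell \in [N]$ is at most $1 + \|B\|^2$. By \eqref{window}, the expected sum over $|x_\ell| \le W$ is $O \big( (1 + \|B\|^2) / (N \eta_N) \big) = o(1)$. The second moments are tight, so the limiting mean is zero.

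Since the $\psi_\ell$ are orthonormal and $\Sigma_{11} = \Im m$, it remains to show that no mass is lost in the limit. Put $\epsilon_\ell(r) = \sum_a \psi_\ell(a)^2 \mathbf{1} \{ N \psi_\ell(a)^2 > r \}$. From the bound $\Im G_{aa}(z^L) \ge (\rho_0 / 2L) \sum_{|x_\ell| \le L} N \psi_\ell(a)^2$, we get
\[
\frac{\rho_0}{2L} \, \E \sum_{|x_\ell| \le L} \epsilon_\ell (4 \pi L) \le \E \big[ \Im G_{aa}(z^L) \, \mathbf{1} \{ \Im G_{aa}(z^L) > 2 \Im m \} \big] .
\]
By Theorem \ref{local} and \eqref{mean}, the right side vanishes as $N \to \infty$ and then $L \to \infty$. The $\epsilon_\ell$ do not depend on $E$. So \eqref{window} shows that the left side equals $(1 + o(1)) (\rho_0 / 2W) \, \E \sum_{|x_\ell| \le W} \epsilon_\ell (4 \pi L)$. This is the required uniform integrability.
\end{proof}

\subsection{Identification of the Limit}

We use two classical facts; see \cite{Meh}. First, the COE of size $d$ is the unique law on symmetric unitary matrices $S$ that is invariant under $S \mapsto V S V^T$ for all $V \in U(d)$. Its eigenangles, multiplied by $d / 2\pi$, converge in law to $\Sine$. Second, $\Sine$ is mixing under translations, because its correlation functions are Pfaffians of a bounded translation invariant kernel that vanishes at infinity.

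\begin{prop}
\label{limit}
Let $\mathcal{E}_N \subseteq \R$ be deterministic Borel sets with $\PP (E \in \mathcal{E}_N)$ bounded away from $0$. Conditionally on $E \in \mathcal{E}_N$, the point process $\sum_\ell \delta_{x_\ell}$ converges in law to $\Sine$.
\end{prop}

\begin{proof}
The conditioning preserves tightness and convergence in probability, and it leaves $\sigma$ uniform and independent of $E$. Let $\mathsf{X} = \sum_\ell \delta_{\mathsf{x}_\ell}$ be a subsequential limit. Its intensity is at most a constant multiple of Lebesgue measure. So, almost surely, it has no point at $0$ and $\sum_\ell \mathsf{x}_\ell^{-2} < \infty$.

Fix an even integer $d \ge 4$, and let $J$ consist of $d/2$ independent uniform indices. Write $g_\ell = (g_\ell(a))_{a \in J} \in \R^d$. By Lemma \ref{marks}, these vectors converge in law, jointly with the points, to vectors $\mathsf{g}_\ell$ that are independent standard Gaussians given $\mathsf{X}$.

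\emph{Step 1: the limit of $M_J(E)$.} By \eqref{spectral},
\[
M_J(E) = \Re M_J(z^L) + \frac1\pi \sum_\ell f_L(x_\ell) \, g_\ell g_\ell^T, \qquad f_L(x) = \frac{L^2}{x (x^2 + L^2)} .
\]
The terms with $|x_\ell| > W$ have total norm at most $(L/W) \Tr \Im M_J(z^L)$, whose mean is $O(L/W)$ by \eqref{mean}. Hence the sum converges in law to $\sum_\ell f_L(\mathsf{x}_\ell) \mathsf{g}_\ell \mathsf{g}_\ell^T$, jointly for finitely many $L$. By Theorem \ref{local}, $\Re M_J(z^L)$ vanishes in probability as $N \to \infty$ and then $L \to \infty$. It follows that $\pi^{-1} \sum_\ell f_L(\mathsf{x}_\ell) \mathsf{g}_\ell \mathsf{g}_\ell^T$ has a limit $\mathsf{M}$ in probability as $L \to \infty$, and that $M_J(E)$ converges in law to $\mathsf{M}$.

Given $\mathsf{X}$, the sum $\sum_\ell f_L(\mathsf{x}_\ell) (\mathsf{g}_\ell \mathsf{g}_\ell^T - \Id)$ converges in $L^2$ as $L \to \infty$. So $\sum_\ell f_L(\mathsf{x}_\ell)$ has a limit $\mathsf{c}$ in probability, which does not depend on $d$, and
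\begin{equation}
\label{series}
\pi \mathsf{M} = \mathsf{c} \Id + \sum_\ell \frac{\mathsf{g}_\ell \mathsf{g}_\ell^T - \Id}{\mathsf{x}_\ell} .
\end{equation}

\emph{Step 2: the symmetry group.} Let $\mathsf{S} = (\mathsf{M} + \ii)(\mathsf{M} - \ii)^{-1}$, which is symmetric and unitary. Let $\Gamma$ be the closed group of $V \in U(d)$ for which $V \mathsf{S} V^T$ has the same law as $\mathsf{S}$. By \eqref{series}, $\Gamma$ contains $O(d)$.

Consider the real symplectic coordinates $\widehat{F} = \Sigma^{1/2} F$ and $\widehat{Y} = \Sigma^{-1/2} (Y - (\Re K_*) F)$. They turn the graph of $K_J$ into that of $M_J$, and the graph of $K_* \otimes \Id$ into that of $\ii \Id$. Identify a real pair with $\widehat{Y} + \ii \widehat{F} \in \C^d$. The real map $\mathcal{T}$, for two indices of $J$, preserves the graph of $\ii \Id$, so it is complex linear under this identification. It is also symplectic, so it is given by a unitary matrix $V$.

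The real graph of a real symmetric matrix $M$ is $(M + \ii) \R^d$. If we write it as $O \R^d$ with $O$ unitary, then $O O^T = (M + \ii)(M - \ii)^{-1}$. By Lemma \ref{switching}, a transposition therefore acts on this transform of $M_J(E)$ by $S \mapsto V S V^T$. It also preserves the law of $M_J(E)$. Passing to the limit gives $V \in \Gamma$.

In a real orthonormal basis, $V = V_0 \oplus \Id_{d-2}$. The block $V_0$ is not real, since $\mathcal{T}$ does not preserve $\{ F = 0 \} = \R^d$. So $V^T V$ is not scalar and does not commute with $\mathfrak{so}(d)$. Equivalently, $V \mathfrak{so}(d) V^{-1} \ne \mathfrak{so}(d)$. The Lie algebra of $\Gamma$ thus meets $\mathfrak{su}(d)$ in an $SO(d)$-invariant subspace that strictly contains $\mathfrak{so}(d)$. The complement of $\mathfrak{so}(d)$ in $\mathfrak{su}(d)$ is $\ii$ times the space of traceless real symmetric matrices, which is irreducible. We conclude that $\Gamma \supseteq SU(d)$.

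The group $SU(d)$ acts transitively on the symmetric unitary matrices of a given determinant. So an $SU(d)$-invariant law is determined by the law of the determinant. In particular, $e^{2 \pi \ii / d} \mathsf{S}$ has the same law as $\mathsf{S}$. If $\upsilon$ is an independent uniform point of $[0,1]$, then the law of $e^{2 \pi \ii \upsilon / d} \mathsf{S}$ is invariant under all of $U(d)$, so it is the COE.

\emph{Step 3: large $d$.} Split the sum in \eqref{series} at $|\mathsf{x}_\ell| = W$. Given $\mathsf{X}$, the part with $|\mathsf{x}_\ell| > W$ has expected squared Hilbert-Schmidt norm $d(d+1) \sum_{|\mathsf{x}_\ell| > W} \mathsf{x}_\ell^{-2}$. Hence
\[
\Big\| \frac{\pi \mathsf{M}}{d} - \sum_{|\mathsf{x}_\ell| \le W} \frac{\mathsf{g}_\ell \mathsf{g}_\ell^T}{d \, \mathsf{x}_\ell} \Big\| \to 0
\]
in probability, as $d \to \infty$ and then $W \to \infty$. The finitely many vectors $\mathsf{g}_\ell / \sqrt{d}$ in this sum are asymptotically orthonormal. By Weyl's inequality, the eigenvalues of $\pi \mathsf{M} / d$ converge to the points $1 / \mathsf{x}_\ell$, with multiplicity, away from the origin.

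The eigenvalues of $\mathsf{M}$ are $\cot (\theta_j / 2)$, where $\theta_j \in (-\pi, \pi]$ are the eigenangles of $\mathsf{S}$. Therefore $\sum_j \delta_{d \theta_j / 2\pi}$ converges in law to $\mathsf{X}$ as $d \to \infty$. By Step 2, the law of $\mathsf{X}$ is invariant under translation by $1$, and the translate of $\mathsf{X}$ by $\upsilon$ is $\Sine$.

This exhibits $\Sine$ as an average of laws that are invariant under translation by $1$. Since $\Sine$ is mixing, it is ergodic for that translation, so almost every one of these laws equals $\Sine$. Since $\Sine$ is stationary, $\mathsf{X}$ itself has this law.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{sine}]
We may take $F$ real. For $e$ in a small neighborhood of $I$, set $\Delta_N(e) = \E F(\mathcal{X}_{N,e}) - \E F(\Sine)$, and set $\Delta_N = 0$ elsewhere. Since $\rho(E) \to \rho_0$ in probability, Proposition \ref{limit} also holds for $\mathcal{X}_{N,E}$.

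Fix $\epsilon > 0$. If either of the sets $\{ \pm \Delta_N > \epsilon \}$ contained $E$ with probability bounded below along a subsequence, then taking it as $\mathcal{E}_N$ would contradict that proposition. So $(|\Delta_N| * P_{\eta_N})(E_0) \to 0$. By \eqref{iterated},
\[
\lim_{j \to \infty} \limsup_{N \to \infty} \, (|\Delta_N| * P_{1/j})(E_0) = 0
\]
for every regular $E_0$, and hence for almost every $E_0 \in I$. For $e \in I$ and $\eta \le |I|$, we have $\int_I P_\eta (e - E_0) \, dE_0 \ge 1/4$. Thus $\int_I |\Delta_N| \le 4 \int_I |\Delta_N| * P_{1/j}$ for large $j$. The integrands are uniformly bounded, so the reverse Fatou lemma and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
Let $f$ be continuous and compactly supported in $[0, \infty)$. For a configuration $\mathcal{X}$ with ordered points $x_\ell$, put $\Theta_W(\mathcal{X}) = W^{-1} \sum_{x_\ell \in [0,W]} f(x_{\ell+1} - x_\ell)$. This function is almost surely continuous at $\Sine$, and it is bounded by a multiple of $\mathcal{X}([0,W])$.

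Let $e$ be uniform in $I$. The count $\mathcal{X}_{N,e}([0,W])$ converges in law by Theorem \ref{sine}. Its mean converges to $W$, by convergence of the empirical spectral distribution. This is also the mean of the limit, so the count is uniformly integrable. By the ergodic theorem, $\Theta_W(\Sine) \to \int f d\mathfrak{p}$ in $L^1$ as $W \to \infty$. Therefore
\[
\lim_{W \to \infty} \limsup_{N \to \infty} \int_I \E \Big| \Theta_W (\mathcal{X}_{N,e}) - \int f d\mathfrak{p} \Big| \, \rho(e) \, de = 0 .
\]
For fixed $W$, Fubini's theorem and the uniform continuity of $\rho$ and $f$ give
\[
\int_I \Theta_W (\mathcal{X}_{N,e}) \, \rho(e) \, de = \frac1N \sum_{\lambda_\ell \in I} f \big( N \rho(\lambda_\ell) (\lambda_{\ell+1} - \lambda_\ell) \big) + o(1)
\]
in probability. Here we used that only $o(N)$ eigenvalues lie within $O(1/N)$ of the endpoints of $I$. Since the proportion of eigenvalues in $I$ tends to $\int_I \rho$, the theorem follows.
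\end{proof}

\begin{proof}[Proof of Theorem \ref{vectors}]
The empirical law of $\sqrt{N} \psi_\ell$ has second moment $1$. So $d_\ell \le 2$, and Lemma \ref{marks} gives $\max_{|x_\ell| \le 1} d_\ell \to 0$ in probability. The number of $\ell$ with $|x_\ell| \le 1$ is uniformly integrable, by Proposition \ref{limit} and the convergence of its mean. Hence $\E \sum_{|x_\ell| \le 1} d_\ell \to 0$. By \eqref{window} and \eqref{iterated},
\[
\lim_{j \to \infty} \limsup_{N \to \infty} \frac1N \E \sum_\ell d_\ell \, P_{1/j} (\lambda_\ell - E_0) = 0
\]
for almost every $E_0 \in I$. The upper limit in $N$ is at most $(2/\pi) \Im m(E_0 + \ii / j)$, which is bounded uniformly in $j$ and $E_0 \in I$. We now integrate over $E_0$ as in the proof of Theorem \ref{sine}.
\end{proof}

\appendix

\section{Macroscopic Estimates}
\label{Appendix}

For a matrix $X$, let $\Delta X$ denote its diagonal part, and put $\|X\|_2^2 = N^{-1} \Tr X X^*$. We use two known results.

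\begin{prop}[{\cite[Theorem 1.2]{ACDGM}}]
\label{free}
Suppose that $\|A\|$ and $\|B\|$ are bounded. Let $X_1, \ldots, X_n$ be fixed polynomials, evaluated alternately at $A$ and at $B_\sigma$. Then $\E \| \Delta [ (X_1 - \Delta X_1) \cdots (X_n - \Delta X_n) ] \|_2^2 \to 0$.
\end{prop}

In \cite{ACDGM} both matrices are permutation invariant. This is arranged by conjugating the pair by a second independent permutation, which does not change the norm above.

\begin{prop}[\cite{Bia}]
\label{biane}
Let $\mathsf{a}$ and $\mathsf{b}$ be free self-adjoint operators with laws $\mu_A$ and $\mu_B$, affiliated with a von Neumann algebra with tracial state $\operatorname{tr}$. For bounded Borel $f$ and $z \in \HH$,
\[
\operatorname{tr} \big[ f(\mathsf{b}) (\mathsf{a} + \mathsf{b} - z)^{-1} \big] = \int \frac{f(x)}{x - w_B(z)} \, \mu_B(dx) .
\]
\end{prop}

\begin{proof}[Proof of Lemma \ref{macro}]
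Homogeneity implies that $f(B)_{aa} \to \int f d\mu_B$ in $L^1$ for every bounded continuous $f$, and likewise for $A$. With \textbf{A2}, this shows that $N^{-1} \Tr (B^2 - \chi_r(B)^2)$ vanishes as $N \to \infty$ and then $r \to \infty$. Since also $\E B_{ac}^2 = O(1/N)$, part (1) follows.

For (2), first let $f$ and $g$ be bounded. The off-diagonal claim then follows from the bound on the operator norm. For the diagonal claim, suppose that $\|A\|$ and $\|B\|$ are bounded. By homogeneity, each $\Delta X_i$ in Proposition \ref{free} may be replaced by the corresponding scalar. Every polynomial $q$ in two noncommuting variables is a linear combination of the identity and of alternating products centered in this way. Hence $q(A, B_\sigma)_{aa} \to \operatorname{tr} q(\mathsf{a}, \mathsf{b})$ in $L^1$. Uniform approximation by polynomials and Proposition \ref{biane} give the claim.

For general $A$ and $B$, replace them by $\chi_r(A)$ and $\chi_r(B)$, which are again homogeneous. This changes $f(B_\sigma) G g(B_\sigma)$ by a matrix of bounded norm and of rank at most $(\epsilon_r + o(1)) N$, where $\epsilon_r \to 0$. The change in a random diagonal entry is then $O(\epsilon_r) + o(1)$ in $L^1$. The same bound holds for the trace in Proposition \ref{biane}, so we may let $r \to \infty$. Finally, to allow $f$ and $g$ of linear growth, we truncate them and use the uniform integrability from (1). The error is controlled by the bound $\E | (X G X')_{ac} | \le \|X\|_2 \|X'\|_2 / \Im z$ for functions $X$ and $X'$ of $B_\sigma$, which also holds for the $(a,a)$ entry.

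For (3), the difference of the two sides is the real part of an analytic function of $z$. By (2), the derivative of that function converges in probability, locally uniformly, to
\[
m(z) \big( w_A'(z) + w_B'(z) - 1 \big) - \frac{m'(z)}{m(z)} ,
\]
which is zero by \eqref{subordination}. So it suffices to show that the difference at $z = \ii y$ vanishes as $N \to \infty$ and then $y \to \infty$. Interpolating linearly between $H - \ii y$ and $A - w_A(\ii y)$ gives
\[
\frac1N \Big| \log |\det (H - \ii y)| - \log |\det (A - w_A(\ii y))| \Big| \le \frac{\|B\|_2 + |w_A(\ii y) - \ii y|}{y} ,
\]
which tends to $0$. Both $N^{-1} \log |\det (B - w_B(\ii y))|$ and $- \log |m(\ii y)|$ equal $\log y + o(1)$ in this limit. This proves (3).
\end{proof}

\begin{lem}
\label{aeregular}
Almost every point of a bulk interval is regular.
\end{lem}

\begin{proof}
The functions $m$, $w_A$, and $w_B$ map $\HH$ to itself, so they have finite boundary values almost everywhere. At such a point of a bulk interval, $\Im m > 0$, and \eqref{subordination} gives $\Im w_A + \Im w_B > 0$. Say $\Im w_A > 0$. Since $\mu_A$ is not a point mass, the Cauchy-Schwarz inequality gives $|m|^2 < \int |x - w_A|^{-2} \mu_A(dx) = \Im m / \Im w_A$. Hence $\Im w_B = \Im m / |m|^2 - \Im w_A > 0$.

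For $z \in \HH$, with all functions evaluated at $z$, we have
\[
| m_A'(w_A) - m^2 | \le \int \Big| \frac{1}{x - w_A} - m \Big|^2 \mu_A(dx) = |m|^2 \, \frac{\Im w_B - \Im z}{\Im w_A} ,
\]
and similarly for $B$. The ratio of the two sides of \eqref{regular} is therefore an analytic function on $\HH$ of modulus less than $1$. One minus this ratio is bounded, analytic, and not identically zero, so its boundary values are nonzero almost everywhere.
\end{proof}

\end{document}
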